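\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[2]{\lVert #1\rVert_{#2}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Quasilinear Schr\"odinger equations in the energy space]{Well-posedness of cubic quasilinear Schr\"odinger equations on the line in the energy space}
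\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $iu_t+g(u)u_{xx}=\cN(u,u_x)$ on the real line with a cubic nonlinearity. We prove local well-posedness in $H^s$ for every $s\geq1$ and for data of any size, with a lifespan depending only on the $H^1$-norm. For this equation, this settles the endpoint problem and the large data conjecture of Ifrim and Tataru. As a consequence, the superfluid film equation is globally well-posed in its energy space.
\end{abstract}
\maketitle

\section{Introduction}

This article is concerned with the quasilinear Schr\"odinger equation
\begin{equation}\label{eq_PDE}
\begin{cases}
i\partial_tu+g(u)\partial_x^2u=\cN(u,\partial_xu),\\
u(0)=u_0,
\end{cases}
\end{equation}
for a complex-valued function $u$ on $\R\times\R$. The functions $g:\C\to(0,\infty)$ and $\cN:\C^2\to\C$ are smooth in the real sense, and $\cN(u,z)$ is a polynomial of degree at most two in $(z,\bar z)$. We assume that the equation is \emph{cubic}, that is,
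\begin{equation}\label{eq_cubic}
dg(0)=0,\qquad \cN(u,z)=O\big((|u|+|z|)^3\big)\quad\text{near }(0,0).
\end{equation}
No symmetry or conservation law is assumed.

Examples from physics are provided by the equations
\begin{equation}\label{eq_film}
i\partial_t\psi+\partial_x^2\psi+\Lambda'(|\psi|^2)\,\partial_x^2\big(\Lambda(|\psi|^2)\big)\,\psi+V'(|\psi|^2)\psi=0,
\end{equation}
where $\Lambda$ and $V$ are smooth and real with $V(0)=V'(0)=0$. They take the form \eqref{eq_PDE} after a change of the unknown. The choice $\Lambda(\varrho)=\varrho$ gives the superfluid film equation \cite{Kur}. Smooth solutions of \eqref{eq_film} conserve the mass and the energy
\begin{equation}\label{eq_cons}
\int|\psi|^2\,dx,\qquad \int|\partial_x\psi|^2+\tfrac12\big|\partial_x\Lambda(|\psi|^2)\big|^2-V(|\psi|^2)\,dx,
\end{equation}
so the energy space is $H^1(\R)$.

The leading part of \eqref{eq_PDE} is invariant under $u\mapsto u(\lambda^2t,\lambda x)$, which preserves $\dot H^{1/2}$. The expected threshold for well-posedness is nevertheless $H^1$. The reason is that the equation for $\partial_xu$ contains the nonlinearity of the cubic Schr\"odinger equation, whose natural threshold is $L^2$. Our aim is to prove well-posedness at this threshold.

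\subsection{Known results and main theorem}
Kenig, Ponce and Vega \cite{KPV} developed the local theory of general quasilinear Schr\"odinger equations for smooth localized data. For one-dimensional results at high regularity, see Poppenberg \cite{Pop} and Lim and Ponce \cite{LP}. Marzuola, Metcalfe and Tataru proved that \eqref{eq_PDE} is locally well-posed in $H^s(\R)$ for $s>2$, first for small data \cite{MMT2} and then for large data \cite{MMT3}.

Ifrim and Tataru \cite[Theorem 2]{IT} lowered this to $s>1$ for small data; see \cite{IT2} for higher dimensions. They state that the endpoint $s=1$ is open. They conjecture that \eqref{eq_PDE} is generically ill-posed for $s<1$ \cite[Conjecture 3]{IT}, and that their theorem remains true for large data \cite[Conjecture 4]{IT}. They also obtain global solutions for small data in $H^s$, $s>1$, if the equation is phase invariant, conservative and defocusing.

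For the superfluid film equation, Colin, Jeanjean and Squassina \cite{CJS} studied smooth solutions and the stability of standing waves. We are not aware of an earlier construction of a flow on its energy space.

Let $B_R$ be the closed ball of radius $R$ in $H^1(\R)$ and let $H^\infty=\bigcap_kH^k(\R)$. We solve the endpoint problem and prove the large data conjecture for \eqref{eq_PDE}.

\begin{thm}\label{thm_main}
Assume \eqref{eq_cubic}. For every $R>0$ there are $T,C>0$ with the following properties.
\begin{itemize}
\item[(1)] For every $u_0\in B_R\cap H^\infty$, equation \eqref{eq_PDE} has a unique solution in $C([-T,T];H^\infty)$.
\item[(2)] The map $u_0\mapsto u$ has a unique continuous extension $\Phi_T:B_R\to C([-T,T];H^1)$. The function $u=\Phi_T(u_0)$ solves \eqref{eq_PDE} in the sense of distributions, and $\norm{u}{L^\infty H^1}+\norm{\partial_xu}{L^4_{t,x}}\leq C$.
\item[(3)] For every $s>1$, $\Phi_T$ maps $B_R\cap H^s$ continuously into $C([-T,T];H^s)$.
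\end{itemize}
\end{thm}

As in \cite{IT}, rough solutions are unique as limits of smooth ones. Since $T$ depends only on $R$, conservation laws can be used to iterate the theorem.

\begin{cor}\label{cor_global}
Assume that $V(\varrho)\leq C(\varrho+\varrho^\nu)$ for all $\varrho\geq0$, where $1\leq\nu<3$. If $\Lambda(\varrho)=\varrho$, it suffices that $1\leq\nu<4$. Then \eqref{eq_film} is globally well-posed in $H^s(\R)$ for every $s\geq1$, in the sense of Theorem \ref{thm_main}, and the quantities \eqref{eq_cons} are conserved.
\end{cor}

We do not address ill-posedness below $H^1$. Nor do we treat the variant of \eqref{eq_PDE} in which $g$ depends on $\partial_xu$, which is also discussed in \cite{IT}.

\subsection{Strategy of the proof}
We use division by the resonance function, as in J\"ockel's energy estimates for the periodic dispersion-generalized Benjamin-Ono equation \cite{Joc}. There, the derivative in a three-wave interaction is moved to the lowest frequency, and the symbol is divided by the resonance function. The resulting correction is small at high frequency even for large data. The remainders are controlled by one quadrilinear space-time estimate, and differences of solutions are estimated in a weaker norm. Division by the resonance function goes back to Shatah \cite{Sha}.

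The three-wave resonance functions of the Schr\"odinger equation are bounded below by the product of the largest and the smallest frequency. This is the relation of \cite{Joc} with $\alpha=1$. To exploit it, we flatten the metric as in \cite{BP,IT}, and we move the derivative with a gauge transform of Hayashi--Ozawa type \cite{HO}. After division by the resonance function, $\partial_xu$ is replaced by a function $r$ with
\[
\partial_tr+b\,\partial_yr-i\partial_y^2r\in L^{4/3}_{t,y}+L^1_tL^2_y,
\]
where $\partial_yb$ is quadratic in $(u,\partial_yu)$. Thus the quadrilinear estimate we need is an $L^4$-bound without any loss.

At frequency $N$ the term $b\,\partial_yr$ is perturbative on time intervals of length $N^{-1}$, which is the time scale used in \cite{Joc}. Summing over such intervals would lose derivatives. Instead, we follow each wave packet along its ray, where the integral of the main part of $|\partial_yb|$ is $O(N^{-1})$. Conditions of this kind were introduced in \cite{MMT0} and used in \cite{IT}. We give a short proof without a parametrix, in the spirit of the $L^4$-arguments of Fefferman and C\'ordoba.

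In the linearized equation, two weakly nonresonant interactions remain. As in \cite{IT}, we control them by bilinear estimates of interaction Morawetz type \cite{CGT,PV}. At $s=1$ their sum over frequencies diverges logarithmically. We arrange that the divergent quantity is additive in time. For data of frequency at most $N$, the $L^2$-Lipschitz constant of the flow is then $N^{o(1)}$. Consecutive regularizations of the datum differ by $O(N^{-1})$ in $L^2$, so an argument of Bona--Smith type \cite{BS} still converges.

\subsection{Structure of the paper}
Section \ref{s_pre} contains the notation, the function spaces and the changes of variables. The normal form, the bilinear estimates and the $L^4$-estimate are the subject of Section \ref{s_multi}. They are combined into three energy estimates in Section \ref{s_energy}. Theorem \ref{thm_main} and Corollary \ref{cor_global} are deduced in Section \ref{s_proof}.

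\section{Preliminaries}\label{s_pre}

\subsection{Notation}
Implicit constants may depend on $g$, $\cN$ and $R$, but not on the parameter $\eps$ introduced below. The letters $K,M,N$ denote elements of $\{1,2,4,\dots\}$. We write $f^+=f$, $f^-=\bar f$ and $\tau_hf=f(\cdot-h)$. The \emph{spectrum} of a function is the support of its spatial Fourier transform.

Fix an even smooth function $\varphi$ with $1_{[-1,1]}\leq\varphi\leq1_{[-2,2]}$. For $\varrho>0$ let $P_{\leq\varrho}=\varphi(D/\varrho)$ and $P_{>\varrho}=1-P_{\leq\varrho}$. Put $P_1=P_{\leq1}$ and $P_N=P_{\leq N}-P_{\leq N/2}$ for $N\geq2$. We split $P_N=P_N^++P_N^-$ according to the sign of the frequency, with $P_1^\pm=P_1/2$. Further, we set
\[
\tilde P_M=\sum_{M/4\leq N\leq4M}P_N,\qquad a_{\ll M}=P_{\leq2^{-13}M}a,\qquad A_Mf=M\langle M\cdot\rangle^{-4}*|f|.
\]
The kernels of these operators are bounded in $L^1$. We use freely that convolution with an integrable kernel is bounded in any translation invariant norm.

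A \emph{symbol} is a smooth function $m(\xi_1,\xi_2)$ supported in $\{1\leq\max(|\xi_1|,|\xi_2|)\leq4\}$. The bilinear Fourier multiplier given by $m(\xi_1/M,\xi_2/M)$ is denoted by $B^m_M$. Its kernel is a rescaled Schwartz function, so
\begin{equation}\label{eq_ptw}
|B_M^m(f_1,f_2)|\lesssim A_Mf_1\,A_Mf_2.
\end{equation}
On the right-hand side, $f_j$ may first be projected to the frequencies which the multiplier sees. With $m_*=\varphi(\xi_1/2)\varphi(\xi_2/2)-\varphi(\xi_1)\varphi(\xi_2)$ we have
\begin{equation}\label{eq_prod}
f_1f_2=P_{\leq K}f_1\,P_{\leq K}f_2+\sum_{M\geq K}B_M^{m_*}(f_1,f_2).
\end{equation}

\subsection{Function spaces}
Let $J$ be a time interval of length at most one. For functions of time and space, $L^p$ means $L^p(J\times\R)$ and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(J\times\R)$. We call such a function \emph{regular} if it lies in $C^1(J;H^\infty)$. Define
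\begin{gather*}
X=L^\infty L^2\cap L^4,\qquad X'=L^1L^2+L^{4/3},\\
\norm{f}{\fX}^2=\sum_N\norm{P_Nf}{X}^2,\qquad \norm{G}{\fN}^2=\sum_N\norm{P_NG}{X'}^2.
\end{gather*}

\begin{pro}\label{pro_basic}
The following statements hold.
\begin{itemize}
\item[(1)] We have $\norm{f}{X}\lesssim\norm{f}{\fX}$ and $\norm{G}{\fN}\lesssim\norm{G}{X'}$. Moreover, $\norm{f}{\fX}\lesssim\sup|\langle f,G\rangle|$, where $G$ ranges over regular functions with $\norm{G}{\fN}\leq1$.
\item[(2)] For every symbol $m$ and every bounded function $a$,
\[
\sum_M\norm{B^m_M(f_1,f_2)}{L^2}^2\lesssim\norm{f_1}{L^4}^2\norm{f_2}{L^4}^2,\qquad
\Big\lVert\Big(\sum_MM^2|a-a_{\ll M}|^2\Big)^{1/2}\Big\rVert_{L^4}\lesssim\norm{\partial a}{L^4}.
\]
\item[(3)] Let $\alpha_M$ have spectrum in $\{|\xi|\leq2^{-12}M\}$. If $1/p=1/p_0+1/p_1+1/p_2$ with $1<p,p_1,p_2<\infty$ and $p_0\leq\infty$, then
\[
\Big\lVert\sum_M\alpha_MB^m_M(f_1,f_2)\Big\rVert_{L^p}\lesssim\big\lVert\sup_M|\alpha_M|\big\rVert_{L^{p_0}}\norm{f_1}{L^{p_1}}\norm{f_2}{L^{p_2}}.
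\]
\end{itemize}
\end{pro}
\begin{proof}
These are standard consequences of the Littlewood-Paley and Fefferman-Stein inequalities \cite{Ste}. Part (1) also uses Minkowski's inequality and duality. The second bound in (2) is a square function estimate for $\partial a$.

For the other two bounds, split $m$ into finitely many pieces on each of which two of $|\xi_1|$, $|\xi_2|$, $|\xi_1+\xi_2|$ are at least $1/4$. Then one of $f_1,f_2$ may be replaced by its projection $\tilde P_M$. Since $A_M$ is dominated by the maximal function, \eqref{eq_ptw} gives (2). For (3), pair the sum with $f_3\in L^{p'}$. Now two of $f_1,f_2,f_3$ may be replaced by their projections $\tilde P_M$, and we apply the Cauchy-Schwarz inequality in $M$ to these two factors.
\end{proof}

\subsection{Changes of variables}\label{ss_change}
Fix $R\geq1$, let $\eps>0$ be small, and put $\lambda=\eps^2$ and $\delta=\eps^{9/10}$. We replace $u$ by $u(\lambda^2t,\lambda x)$. By \eqref{eq_cubic} and Taylor's formula, the equation becomes
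\begin{equation}\label{eq_scaled}
u_t-ig(u)u_{xx}=Q(u)[Z],\qquad Z=(u_x,\lambda u).
\end{equation}
Here $Q(u)$ is a quadratic form in $(Z,\bar Z)$ which is smooth in $u$, does not depend on $\lambda$, and satisfies $Q(0)=0$. Data in $B_R$ are turned into data with
\begin{equation}\label{eq_data}
\norm{u(0)}{L^\infty}\leq R,\qquad\norm{Z(0)}{L^2}\leq R\eps.
\end{equation}
Note that $\norm{u(0)}{L^2}\norm{Z(0)}{L^2}$ does not become small.

Until the end of Section \ref{s_multi}, $u$ is a regular solution of \eqref{eq_scaled}, \eqref{eq_data} on $I=[0,T]$, $T\leq1$, which satisfies the bootstrap assumption
\begin{equation}\label{eq_boot}
\norm{u}{L^\infty}\leq R+1,\qquad\norm{Z}{X}\leq\delta.
\end{equation}

\medskip
\textbf{Flattening the metric.}
Put $\sigma=\frac12\log g$ and $y=y_0(t)+\int_0^xe^{-\sigma(u)}dx'$. Then $g\partial_x^2=\partial_y^2-d\sigma[u_y]\partial_y$ and
\[
\partial_y(y_t)=-d\sigma\big[iu_{yy}+Q'\big],
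\]
where $Q'=Q-i\,d\sigma[u_y]u_y$. Define the real function $b=y_t+d\sigma[iu_y]$. We obtain
\begin{equation}\label{eq_by}
b_y=d^2\sigma[u_y,iu_y]-d\sigma[Q']=2\Re\big(i\,\partial_u^2\sigma\,u_y^2\big)-d\sigma[Q'],
\end{equation}
with $\partial_u$ the complex derivative. The first term does not contain $|u_y|^2$, and the coefficients of the second are $O(|u|^2)$. We choose $y_0$ such that $b(t,-\infty)=0$.

From now on we work in the variables $(t,y)$, write $\partial=\partial_y$, and let $Z=(u_y,\lambda u)$. Lebesgue norms in $x$ and $y$ are equivalent. We have $\norm{b}{L^\infty}+\norm{b_y}{L^2}\lesssim\delta^2$. Define
\[
\cD=\partial_t+b\partial,\qquad S=\partial_t-i\partial^2,\qquad\cL=S+b\partial+\tfrac12b_y.
\]
The operator $\cL$ is formally skew-adjoint. The operator on the left of \eqref{eq_scaled} equals
\begin{equation}\label{eq_oper}
\cD-i\partial^2+\big(i\,d\sigma[u_y]-d\sigma[iu_y]\big)\partial.
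\end{equation}
Hence, with a new form $Q$ which has the same properties as before,
\begin{equation}\label{eq_uy}
\cD u-iu_{yy}=Q(u)[Z].
\end{equation}

\medskip
\textbf{Phases and coefficients.}
A \emph{phase} is a function $\Theta=\int_{-\infty}^y\ell(u)[Z]\,dy'$, where $\ell(u)$ is a linear form in $(Z,\bar Z)$, smooth in $u$, with $\ell(0)=0$. We write $\ell(u)[Z]=\omega(u)[u_y]+\lambda\omega_0(u)$, so that $\omega_0=O(|u|^2)$.

A \emph{coefficient} is a smooth function of $u$ and of finitely many phases. It is \emph{decaying} if it vanishes whenever $u=0$. By $\cP_d$ we denote any homogeneous polynomial of degree $d$ in $(Z,\bar Z)$ built with such coefficients. By $\cR$ we denote any finite sum of terms $\cP_0\int_{-\infty}^y(\cP_3+\lambda\cP_2)\,dy'$.

\begin{lem}\label{lem_phase}
We have $\norm{u}{L^\infty}\leq R+C\delta$. Every phase satisfies $|\Theta|\lesssim1$ and
\begin{equation}\label{eq_phase}
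\cD\Theta=\omega[iu_{yy}]+\cP_2+\cR.
\end{equation}
\end{lem}
\begin{proof}
In this proof all coefficients depend only on $u$ and are therefore bounded. We have $\partial\cD\Theta=(\cD+b_y)\Theta_y$. Viewing $\omega$ as a one-form on $\C$, we find
\[
(\cD+b_y)\,\omega[u_y]=\partial\big(\omega[\cD u]\big)+d\omega[\cD u,u_y].
\]
The two-form $d\omega$ is a multiple of the area form. Thus $d\omega[iu_{yy},u_y]=\cP_0\,\partial|u_y|^2=\partial\cP_2+\cP_3$. Also $\lambda(\cD+b_y)\omega_0=\partial\cP_2+\lambda\cP_2$. Using \eqref{eq_uy} and integrating in $y$, we get \eqref{eq_phase}.

It follows that $\Theta_t=\partial\cP_1+\cP_2+b\cP_1+\cR$, so $\norm{\partial_tP_1\Theta}{L^1L^\infty}\lesssim\delta$. Moreover, $\norm{P_{>1}\Theta}{L^\infty}\lesssim\norm{\Theta_y}{L^\infty L^2}\lesssim\delta$ and $|\Theta(0)|\lesssim\norm{u(0)}{L^2}\norm{Z(0)}{L^2}\lesssim1$. This bounds $\Theta$. The same argument, applied to \eqref{eq_uy}, bounds $u$.
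\end{proof}

Consequently, every coefficient $c$ is bounded, and $|c|\lesssim|u|$ if $c$ is decaying. Furthermore,
\begin{gather}
c_y=\cP_1,\qquad c_t=\partial\cP_1+\cP_2+b\cP_1+\cR,\label{eq_coef}\\
\norm{\cP_1}{X}\lesssim\delta,\qquad\norm{\cP_2}{L^2}\lesssim\delta^2,\qquad\norm{\cP_3}{L^{4/3}}+\norm{\cR}{L^1L^\infty}\lesssim\delta^3.\nonumber
\end{gather}

\medskip
\textbf{The gauge transform.}
Put $z=u_y$ and write
\[
Q=h_1z^2+h_2|z|^2+h_3\bar z^2+\lambda(n_1z+n_2\bar z)+\lambda^2n_0.
\]
Let $\Theta$ be the phase with $2i\Theta_y=2h_1z+h_2\bar z+\lambda n_1$. Differentiating \eqref{eq_uy}, and using \eqref{eq_phase}, we get
\begin{align*}
(\cD-i\partial^2)z&=2i\Theta_yz_y+(h_2z+2h_3\bar z+\lambda n_2)\bar z_y+\cP_3,\\
(\cD-i\partial^2)\Theta&=-h_2\bar z_y+\cP_2+\cR.
\end{align*}
We introduce
\[
q=e^\Theta z,\qquad p=\lambda u,
\]
and call $q$, $p$ and $\bar p$ the \emph{waves}. In the equation for $q$, the terms $2i\Theta_yz_y$ and $h_2z\bar z_y$ cancel. Hence there are coefficients $a_Y$ such that
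\begin{equation}\label{eq_q}
\cL q=\sum_{Y\in\{q,p,\bar p\}}a_Y\bar Y\partial\bar q+\cP_3+\cR q,\qquad\cL p=\lambda\cP_2+\cP_3.
\end{equation}
Since $\partial p=\lambda z$, each quadratic term is a derivative modulo $\cP_3+\lambda\cP_2$. Also $S\bar p=\overline{Sp}-2i\lambda\partial\bar z$. Therefore every wave satisfies
\begin{equation}\label{eq_wave}
SY=\partial F_Y+G_Y,\qquad F_Y=\cP_2+b\cP_1+\lambda\cP_1,\qquad G_Y=\cP_3+\lambda\cP_2+\cR\cP_1.
\end{equation}
In particular, $\norm{F_Y}{L^2}+\norm{G_Y}{X'}\lesssim\delta^2$.

\section{Multilinear estimates}\label{s_multi}

The estimates of this section hold on every subinterval of $I$, provided that $\eps$ is small.

\subsection{Estimate of the nonlinearity}
Fix a coefficient $a$, a wave $Y$ and signs $\iota_1,\iota_2$. The associated resonance function is
\[
\Omega=(\xi_1+\xi_2)^2-\iota_1\xi_1^2-\iota_2\xi_2^2.
\]
For $(\iota_1,\iota_2)=(+,+),(-,+),(+,-),(-,-)$ it equals, respectively,
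\begin{equation}\label{eq_res}
2\xi_1\xi_2,\qquad2\xi_1(\xi_1+\xi_2),\qquad2\xi_2(\xi_1+\xi_2),\qquad(\xi_1+\xi_2)^2+\xi_1^2+\xi_2^2.
\end{equation}
For a symbol $m$ we put
\[
T^mv=\sum_MM\,a_{\ll M}B_M^m(Y^{\iota_1},v^{\iota_2}).
\]
By \eqref{eq_prod} with $K=1$ and Proposition \ref{pro_basic}(2),
\begin{equation}\label{eq_para}
\norm{a\,(\partial Y^{\iota_1})v^{\iota_2}-T^{i\xi_1m_*}v}{X'}+\norm{a\,Y^{\iota_1}\partial v^{\iota_2}-T^{i\xi_2m_*}v}{X'}\lesssim\delta\norm{v}{X}.
\end{equation}

\begin{lem}\label{lem_nf}
Suppose that $m=i\Omega n$ for a symbol $n$. Define $\bB=\sum_M\bB_M$ by $\bB_Mv=M^{-1}a_{\ll M}B^n_M(Y^{\iota_1},v^{\iota_2})$. Then
\begin{gather}
|\bB_Mv|\lesssim\delta M^{-1/2}A_Mv,\qquad M\norm{\bB_Mv}{L^2}+\norm{\partial\bB v}{L^2}\lesssim\delta\norm{v}{L^4},\label{eq_nf1}\\
\norm{\bB(\partial F+G)}{X'}\lesssim\delta\big(\norm{F}{L^2}+\norm{G}{X'}\big),\label{eq_nf2}\\
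\norm{\cL\bB v-T^mv-\bB(Sv)}{X'}\lesssim\delta^2\norm{v}{X}.\label{eq_nf3}
\end{gather}
\end{lem}
\begin{proof}
The pointwise bound follows from \eqref{eq_ptw} and $\norm{P_{\leq4M}Y}{L^\infty}\lesssim\delta M^{1/2}$. It shows that $\bB$ has norm $O(\delta)$ on $X$ and on $X'$. The rest of \eqref{eq_nf1} and \eqref{eq_nf2} follows from Proposition \ref{pro_basic}(3), because a derivative only changes the symbol and removes the factor $M^{-1}$.

By the choice of $n$, with $B_M^n=B_M^n(Y^{\iota_1},v^{\iota_2})$,
\[
S\bB v-T^mv-\bB(Sv)=\sum_M\frac1M\Big[a_{\ll M}B_M^n\big((SY)^{\iota_1},v^{\iota_2}\big)+(Sa)_{\ll M}B_M^n-2i\,\partial a_{\ll M}\,\partial B_M^n\Big].
\]
Insert \eqref{eq_wave} and \eqref{eq_coef}. Three contributions contain a derivative: that of $\partial F_Y$, that of the part $\partial\cP_1$ of $Sa$, and the last term. Proposition \ref{pro_basic}(3) bounds them in $L^{4/3}$. For the latter two, $\sup_M|\alpha_M|$ is dominated by the maximal function of some $\cP_1\in L^4$.

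The contributions of $G_Y$ and of $\cP_2+b\cP_1+\cR$ contain no derivative. We apply Bernstein's inequality to $v$ in the first case and to $Y$ in the second. The $M$-th summand is then $O(\delta^2M^{-1/2}\norm{v}{X})$ in $X'$. Finally, $(\cL-S)\bB v$ is bounded by \eqref{eq_nf1}.
\end{proof}

The function $\bB_Mv$ depends only on $P_{\leq4M}v$ and has spectrum in $\{|\xi|\leq9M\}$. Therefore
\begin{equation}\label{eq_Bsmooth}
\norm{P_N\bB v}{X}\lesssim\delta N^{-1/2}\norm{v}{X}.
\end{equation}

The three quadratic terms in \eqref{eq_q} have the signs $(-,-)$, so Lemma \ref{lem_nf} applies to them. Let $\bB$ be the sum of the three resulting operators, and set
\[
r=q-\bB q.
\]
From \eqref{eq_q}, \eqref{eq_wave}, \eqref{eq_para} and Lemma \ref{lem_nf} we obtain
\begin{equation}\label{eq_r}
\norm{f(0)}{L^2}\lesssim\eps,\qquad\norm{f}{X}\lesssim\delta,\qquad\norm{\cL f}{X'}\lesssim\delta^2\qquad\text{for }f\in\{r,p\}.
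\end{equation}

\subsection{Bilinear estimates}
We begin with the commutators of $\cL$ and the frequency projections.

\begin{lem}\label{lem_com}
If $P$ is one of the operators $P_{\leq\varrho}$, $P_N^\pm$, then $\norm{[P,\cL]f}{L^{4/3}}\lesssim\norm{b_y}{L^2}\norm{f}{L^4}$. Moreover,
\[
\sum_N\norm{[P_N^\pm,\cL]f}{L^{4/3}}^2\lesssim\norm{b_y}{L^2}^2\norm{f}{\fX}^2.
\]
\end{lem}
\begin{proof}
The commutators with $b_y$ are bounded by H\"older's inequality and the Littlewood-Paley inequality. If $\kappa$ is the kernel of $P$, then
\[
[P,b]\partial f=\int\kappa'(h)(\tau_hb-b)\tau_hf\,dh-P(b_yf),
\]
which gives the first bound.

For the second, write $f=\sum_MP_Mf$. If $M\leq4N$, then $\norm{[P_N^\pm,b]\partial P_Mf}{L^{4/3}}\lesssim\frac MN\norm{b_y}{L^2}\norm{P_Mf}{L^4}$, and Schur's test applies. If $M\geq8N$, the commutator equals $P_N^\pm(\tilde P_Mb\,\partial P_Mf)$. Its norm in $\ell^2_NL^{4/3}$ is at most $C\norm{\tilde P_Mb_y}{L^2}\norm{P_Mf}{L^4}$, which we sum over $M$ by the Cauchy-Schwarz inequality.
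\end{proof}

Every regular function satisfies
\begin{equation}\label{eq_mass}
\partial_t|f|^2+\partial\big(b|f|^2+2\Im(\bar f\partial f)\big)=2\Re(\bar f\cL f).
\end{equation}
This suggests the quantity
\[
[f]^2=\norm{f}{L^\infty L^2}^2+\norm{\bar f\cL f}{L^1}.
\]
By \eqref{eq_mass}, \eqref{eq_r}, Lemma \ref{lem_com} and $\delta^3\leq\eps^2$, the operators $P$ of that lemma satisfy
\begin{equation}\label{eq_bracket}
[Pr]+[Pp]\lesssim\eps.
\end{equation}

\begin{lem}\label{lem_bil}
Let $f_1,f_2$ be regular with spectra in two intervals at distance $d\geq1/2$. Then
\[
\sup_h\norm{f_1\,\tau_hf_2}{L^2}\lesssim d^{-1/2}[f_1][f_2].
\]
\end{lem}
\begin{proof}
Put $F=f_1\overline{\tau_hf_2}$. By \eqref{eq_mass}, the time derivative of
\[
\iint_{y>y'}|f_1(y)|^2|\tau_hf_2(y')|^2\,dy\,dy'
\]
equals $\int2\Im(\bar F\partial F)+(b-\tau_hb)|F|^2\,dy$, up to terms whose time integral is $O([f_1]^2[f_2]^2)$. The spectrum of $F$ lies in $[d,\infty)$ or in $(-\infty,-d]$, and $|b|\lesssim\delta^2$. Plancherel's theorem finishes the proof.
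\end{proof}

We apply this to the quantities
\[
\nu_N=N^{1/2}\max_Y\sup_h\norm{u\,\tau_hP_NY}{L^2},
\]
where $Y$ ranges over the waves. Split $u=\lambda^{-1}P_{\leq N/8}p+P_{>N/8}u$ and $q=r+\bB q$. Each of $\norm{P_{>N/8}u}{L^4}$, $\norm{P_N\bB q}{L^2}$ and $\norm{P_Np}{L^2}$ is $O(N^{-1})$. Lemma \ref{lem_bil} and \eqref{eq_bracket} therefore give
\begin{equation}\label{eq_nu}
\nu_N\lesssim\eps^{-1}\sum_\pm[P_N^\pm r]+N^{-1/2}\lesssim1.
\end{equation}

Next, we restrict low frequencies to fast rays. For $k\in\R$ put
\[
\norm{f}{(k)}=\sup_y\norm{f(t,y+2kt)}{L^2_t}.
\]

\begin{lem}\label{lem_ray}
There is $C_0$ such that $\norm{P_{\leq K}Y}{(k)}\lesssim\delta K^{-1/2}$ for all waves $Y$ and all $|k|\geq C_0K$.
\end{lem}
\begin{proof}
Let $f$ be $P_{\leq K}r$ or $P_{\leq K}p$. Integrating \eqref{eq_mass} over the region to the right of a ray, we get
\[
(2|k|-1)\norm{f}{(k)}^2\leq2\norm{f}{(k)}\norm{\partial f}{(k)}+C[f]^2.
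\]
Since $\norm{\partial f}{(k)}\lesssim K\norm{f}{(k)}$, this and \eqref{eq_bracket} give $\norm{f}{(k)}\lesssim\eps K^{-1/2}$.

It remains to pass from $r$ to $q$, for which we use \eqref{eq_nf1}. If $4M\leq K$, then $\norm{P_{\leq K}\bB_Mq}{(k)}\lesssim\delta M^{-1/2}\norm{P_{\leq K}q}{(k)}$, and the sum of these terms can be absorbed. If $4M>K$, then $\norm{P_{\leq K}\bB_Mq}{L^2L^\infty}\lesssim\delta^2K^{1/2}M^{-1}$, which sums to $O(\delta^2K^{-1/2})$.
\end{proof}

\subsection{Quadrilinear estimate}
The aim of this subsection is the following bound.

\begin{pro}\label{pro_str}
For every regular $f$ and every time $t_0$,
\[
\norm{f}{\fX}\lesssim\norm{f(t_0)}{L^2}+\norm{\cL f}{\fN}.
\]
\end{pro}

We need three lemmas. The first uses no oscillation in time.

\begin{lem}\label{lem_quad}
For $k\in\R$ let $f_k$ have spectrum in $[k-1,k+1]$, and suppose that $|f_k(t,y)|\leq F_k(y-2kt)$. Then $\norm{\int f_k\,dk}{L^4}\lesssim\norm{F_k(y)}{L^2_{k,y}}$.
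\end{lem}
\begin{proof}
Put $c(k)=\norm{F_k}{L^2}$. We have $\norm{f_kf_l}{L^2}\lesssim\langle k-l\rangle^{-1/2}c(k)c(l)$. Indeed, this follows from Bernstein's inequality if $|k-l|\leq1$, and from the change of variables $(t,y)\mapsto(y-2kt,y-2lt)$ otherwise.

The integral of $f_{k_1}\bar f_{k_2}f_{k_3}\bar f_{k_4}$ vanishes unless
\[
(k_1,k_2,k_3,k_4)=(k+\alpha,\,k,\,k+\alpha',\,k+\alpha+\alpha'+\theta)\quad\text{with }|\theta|\leq4.
\]
By symmetry we may assume $|\alpha'|\leq|\alpha|$. Pairing $k_1$ with $k_2$ and $k_3$ with $k_4$, we bound that integral by
\[
C\langle\alpha\rangle^{-1}\big(c(k)^2c(k+\alpha)^2+c(k+\alpha')^2c(k+\alpha'+\alpha+\theta)^2\big).
\]
Integration in $k$, then in $\alpha'$, and then in $\alpha$ and $\theta$ gives $C\norm{c}{L^2}^4$.
\end{proof}

\begin{lem}\label{lem_packet}
There is $\eta>0$ with the following property. Let $N\geq8$, and let $b^\flat$ be real with $|b^\flat|\leq1$ and
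\begin{equation}\label{eq_rayhyp}
\int|\partial b^\flat(t,y+2kt)|\,dt\leq\eta N^{-1}\qquad\text{for all }y\in\R,\ |k|\geq N/8.
\end{equation}
If $f$ is regular with spectrum in $\{N/4\leq|\xi|\leq4N\}$, then
\[
\norm{f}{L^4}\lesssim\norm{f}{L^\infty L^2}+\norm{Sf+b^\flat\partial f}{X'}.
\]
\end{lem}
\begin{proof}
Let $\Pi_k=\varphi(2(D-k))$. Its kernel is $e^{ikh}\psi(h)$ for a Schwartz function $\psi$. Put $f_k=\Pi_kf$, which vanishes for $|k|<N/8$. Then $\int f_k\,dk$ is a constant multiple of $f$, and
\begin{equation}\label{eq_planch}
\int|f_k(y)|^2dk=2\pi\int|\psi(h)|^2|f(y-h)|^2dh.
\end{equation}
Define $F_k(y)=\sup_t|f_k(t,y+2kt)|$ and $W=\norm{F_k(y)}{L^2_{k,y}}$, which is finite because $f$ is regular. By Lemma \ref{lem_quad} it suffices to bound $W$.

With $G=Sf+b^\flat\partial f$ we have
\begin{gather*}
(\partial_t+2k\partial)f_k=i(k^2-kb^\flat)f_k+\Pi_kG+E_k-C_k,\\
E_k=i(\partial-ik)^2f_k-b^\flat(\partial-ik)f_k,\qquad C_k=[\Pi_k,b^\flat]\partial f.
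\end{gather*}
The first term on the right does not change $|f_k|$. Hence
\[
W\lesssim\norm{f}{L^\infty L^2}+\norm{\Pi_kG}{*}+\norm{E_k}{*}+\norm{C_k}{*},
\]
where $\norm{G_k}{*}$ is the norm of $\int|G_k(t,y+2kt)|\,dt$ in $L^2(\{|k|\geq N/8\}\times\R)$.

Minkowski's inequality and Plancherel's theorem give $\norm{E_k}{*}\lesssim\norm{f}{L^1L^2}$ and $\norm{\Pi_kG}{*}\lesssim\norm{G}{L^1L^2}$. We also have $\norm{\Pi_kG}{*}\lesssim\norm{G}{L^{4/3}}$ by duality. Indeed, if $|e_k(t,y)|\leq F_k'(y-2kt)$, then Lemma \ref{lem_quad} applies to $\Pi_ke_k$ with the majorant $|\psi|*F'_k$.

To bound $C_k$, put $\mathsf w=\langle\cdot\rangle^{-2}*|\partial b^\flat|$. Then $\tau_h\mathsf w+|\tau_hb^\flat-b^\flat|\lesssim\langle h\rangle^2\mathsf w$, and $\mathsf w$ satisfies \eqref{eq_rayhyp} up to a constant. As in \eqref{eq_planch},
\[
\int|C_k|^2dk\lesssim\mathsf w^2\,\big(\langle\cdot\rangle^{-4}*|\partial f|^2\big).
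\]
We use the Cauchy-Schwarz inequality along each ray, then $|\partial f|\lesssim NA_Nf$, and then \eqref{eq_planch}. This yields
\begin{align*}
\norm{C_k}{*}^2&\lesssim\frac\eta N\iiint\frac{|C_k|^2}{\mathsf w}\lesssim\frac\eta N\iint\mathsf w|\partial f|^2\lesssim\eta N\iint\mathsf w|f|^2\\
&\lesssim\eta N\iiint\mathsf w|f_k|^2\leq\eta N\iint F_k(y)^2\int\mathsf w(t,y+2kt)\,dt\,dy\,dk\lesssim\eta^2W^2.
\end{align*}
For small $\eta$ this term is absorbed.
\end{proof}

The high frequencies of $u$ prevent us from verifying \eqref{eq_rayhyp} for $b$ itself. We remove their contribution with the help of \eqref{eq_by}.

\begin{lem}\label{lem_b}
For every $K$ there are real functions with $b=b^\flat+\partial_t\beta+b_1+b_2$ and
\begin{gather*}
\norm{b^\flat}{L^\infty}\lesssim\delta^2,\qquad\int|\partial b^\flat(t,y+2kt)|\,dt\lesssim\delta^2K^{-1}\quad(y\in\R,\ |k|\geq C_0K),\\
\norm{\beta}{L^\infty}+\norm{\beta_y}{L^2}\lesssim\delta^2K^{-2},\qquad\norm{b_1}{L^2}\lesssim\delta^2K^{-1},\qquad\norm{b_2}{L^1L^\infty}\lesssim K^{-1}.
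\end{gather*}
\end{lem}
\begin{proof}
By \eqref{eq_by}, $b$ is the real part of a finite sum of terms $\int_{-\infty}^yc\,Y_1^{\iota_1}Y_2^{\iota_2}$. In each of them, either $|c|\lesssim|u|^2$ or the integrand is $cq^2$. Expand the product by \eqref{eq_prod}. The low-frequency terms define $b^\flat$, and Lemma \ref{lem_ray} gives the required bounds. It remains to treat the terms with $M\geq K$. Note that any integrand which is $O(M^{-1})$ in $L^1$ can be assigned to $b_2$.

Suppose that $|c|\lesssim|u|^2$. Split $m_*=i(\xi_1+\xi_2)m'+m''$, where $|\xi_1|,|\xi_2|\geq1/4$ on the support of $m''$. By \eqref{eq_ptw} and \eqref{eq_nu}, $\norm{cB_M^{m''}}{L^1}\lesssim M^{-1}$. The other piece is
\[
M^{-1}\partial\big(cB_M^{m'}\big)-M^{-1}c_yB_M^{m'}.
\]
Its two terms contribute to $b_1$ and $b_2$, respectively.

For the integrand $cq^2$, put $n=im_*/(\xi_1^2+\xi_2^2)$ and $B_M^n=B_M^n(q,q)$. Then
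\[
M^2cB_M^{m_*}(q,q)=\partial_t\big(cB_M^n\big)-c_tB_M^n-2cB_M^n(Sq,q).
\]
The first term leads to $\beta=\Re\sum_{M\geq K}M^{-2}\int_{-\infty}^ycB_M^n$, which satisfies the stated bounds. By \eqref{eq_coef} and \eqref{eq_wave}, the other two terms equal $\partial(\cP_1B_M^n)$ plus a function which is $O(\delta^3M)$ in $L^1$. The latter goes to $b_2$. The former goes to $b_1$, since $\norm{B_M^n}{L^\infty}\lesssim\delta^2M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_str}]
By Lemma \ref{lem_com}, it suffices to prove
\[
\norm{f}{X}\lesssim\norm{f(t_0)}{L^2}+\norm{\cL f}{X'}
\]
for $f$ in the range of $P_N$. Identity \eqref{eq_mass} gives $\norm{f}{L^\infty L^2}^2\leq\norm{f(t_0)}{L^2}^2+2\norm{f}{X}\norm{\cL f}{X'}$. So we only need
\begin{equation}\label{eq_strblock}
\norm{f}{L^4}\lesssim\norm{f}{L^\infty L^2}+\norm{\cL f}{X'}.
\end{equation}
For bounded $N$ this follows from Bernstein's inequality. For large $N$, choose $K$ such that $N/K$ is a fixed constant exceeding $\max(8C_0,64)$.

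Apply $P_{\leq K}$ to the decomposition of Lemma \ref{lem_b}. This preserves all bounds, and we keep the names of the four pieces. Their sum is now $b'=P_{\leq K}b$. The function $G=(S+b'\partial)f$ has spectrum in $\{|\xi|\leq3N\}$. Since $\norm{b-b'}{L^2}\lesssim\delta^2N^{-1}$, we have $\norm{G-\cL f}{X'}\lesssim\delta^2\norm{f}{L^4}$.

Put $\tilde f=f+\beta f_y$. Then $\norm{\tilde f-f}{X}\lesssim\delta^2\norm{f}{X}$, and
\begin{align*}
(S+b^\flat\partial)\tilde f={}&G+\beta G_y-(b_1+b_2)f_y+(b'\beta_y-\beta b'_y-i\beta_{yy})f_y\\
&-2i\beta_yf_{yy}-(b'-b^\flat)\partial(\beta f_y).
\end{align*}
All functions here have frequency $O(N)$. By Lemma \ref{lem_b}, the right-hand side is bounded in $X'$ by $C(\norm{G}{X'}+\delta^2\norm{f}{X}+\norm{f}{L^\infty L^2})$. Lemma \ref{lem_packet}, applied to $\tilde f$, gives \eqref{eq_strblock}.
\end{proof}

For later use, put $[f]_N=\sum_\pm\big(\norm{P_N^\pm f}{X}+[P_N^\pm f]\big)$. Lemma \ref{lem_com} shows that
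\begin{equation}\label{eq_sumbr}
\sum_N[f]_N^2\lesssim\norm{f}{\fX}^2+\norm{\cL f}{\fN}^2.
\end{equation}

\section{Energy estimates}\label{s_energy}

We measure the high frequencies of the datum by
\begin{equation}\label{eq_gamma}
\gamma(N)=N^{-1/4}+\inf_{f\in H^1}\Big(\norm{\partial_xu(0)-f}{L^2}+N^{-1/4}\norm{f}{H^1}\Big),\qquad\Sigma=1+\eps^{-2}\sum_N\gamma(N)^2.
\end{equation}
Note that $N^{1/4}\gamma(N)$ is nondecreasing.

Differences and derivatives of solutions satisfy equations of the following form in the variables $(t,x)$:
\begin{equation}\label{eq_lin}
v_t-ig(u)v_{xx}=\ell_1(u)[Z]v_x+\ell_2(u)[Z]\bar v_x+\ell_3(u)[u_{xx},v]+O\big((|Z|^2+\lambda)|v|\big)+G.
\end{equation}
Here $\ell_1,\ell_2$ are real-linear and $\ell_3$ is real-bilinear. These forms are smooth in $u$, independent of $\lambda$, and vanish at $u=0$.

\begin{lem}\label{lem_energy}
Let $u$ be a regular solution of \eqref{eq_scaled}, \eqref{eq_data} on $I=[0,T]$, $T\leq1$. If $\eps$ is sufficiently small, then:
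\begin{itemize}
\item[(1)] The bounds \eqref{eq_boot} hold, and $\norm{Z}{X}\lesssim\eps$.
\item[(2)] We have $\norm{P_{>N}q}{X}\lesssim\gamma(N)$ and $\sum_N\log(2N)\,\nu_N^2\lesssim\Sigma$.
\item[(3)] Every regular solution of \eqref{eq_lin} on an interval $[t_0,t_1]\subset I$ satisfies
\[
\norm{v}{X}\leq e^{C\Sigma}\big(\norm{v(t_0)}{L^2}+\norm{G}{X'}\big).
\]
\end{itemize}
In \textup{(3)}, the constant $C$ and the required smallness of $\eps$ also depend on the forms $\ell_j$ and on the implicit constant in \eqref{eq_lin}.
\end{lem}

\subsection{Proof of the first energy estimate}
Assume \eqref{eq_boot}. Proposition \ref{pro_str} and \eqref{eq_r} give $\norm{r}{\fX}+\norm{p}{\fX}\lesssim\eps+\delta^2\lesssim\eps$. Since $\bB$ has norm $O(\delta)$ on $X$, it follows that $\norm{q}{X}\lesssim\eps$, and so $\norm{Z}{X}\lesssim\eps$. Together with Lemma \ref{lem_phase}, this strictly improves \eqref{eq_boot}. By \eqref{eq_data}, the bounds \eqref{eq_boot} hold for small $T$, and a continuity argument completes the proof.

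\subsection{Proof of the second energy estimate}
Put $\varpi(h)=\norm{\tau_hq-q}{X}+|h|^{1/4}$. We claim that
\begin{equation}\label{eq_transl}
\norm{\tau_h\cL r-\cL r}{X'}+\norm{\tau_hb_y-b_y}{L^2}\lesssim\delta\,\varpi(h).
\end{equation}
The derivation of \eqref{eq_r} writes $\cL r$ as a finite sum of translation invariant real-multilinear expressions. Their arguments are of four kinds, and the estimates given there use only the following norms:
\[
\text{coefficients in }L^\infty,\qquad\cP_1\text{ in }X,\qquad b\text{ in }L^2L^\infty,\qquad\cR\text{ in }L^1L^\infty.
\]
Here $a-a_{\ll M}$ is regarded as a linear function of $a_y=\cP_1$. Each expression has at least two arguments of the last three kinds, and these are $O(\delta)$. The same is true of $b_y=\cP_2$.

It therefore suffices to check that $\tau_h$ changes each argument by $O(\varpi(h))$. For coefficients and for $b$, this holds because their derivatives are bounded in $L^\infty L^2$ and in $L^2$, respectively. For $\cR$ it holds because $\cP_3+\lambda\cP_2$ is bounded in $L^{4/3}$. Finally, $\cP_1$ is a combination of $q^\pm$ and $p^\pm$ with coefficients, and $\norm{\partial p}{X}\lesssim1$. This proves \eqref{eq_transl}.

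Define
\[
\rho(N)=\norm{P_{>N}r}{\fX}+\norm{\cL P_{>N}r}{X'},\qquad\varsigma(N)=N^{-1/4}+\sum_{K\leq N}\frac KN\rho(K).
\]
By \eqref{eq_Bsmooth}, $\norm{P_{>K}q}{X}\lesssim\rho(K)+K^{-1/2}$. A dyadic decomposition of $q$ then gives $\varpi(h)\lesssim(1+N|h|)\varsigma(N)$. Since $P_{>N}f$ is an average of the differences $f-\tau_hf$ at the scale $N^{-1}$, \eqref{eq_transl} implies
\[
\norm{P_{>N}\cL r}{X'}+\norm{P_{>N/8}b_y}{L^2}\lesssim\delta\,\varsigma(N).
\]

We have $\cL P_{>N}r=P_{>N}\cL r+[P_{\leq N},\cL]r$. In the commutator, split $r=P_{>N/8}r+P_{\leq N/8}r$. The first part is $O(\varsigma(N))$ in $L^4$. On the second part, $b$ may be replaced by $P_{>N/8}b$. By the first bound of Lemma \ref{lem_com}, the commutator is thus $O(\delta\varsigma(N))$ in $X'$. Also $\norm{P_{>N}r(0)}{L^2}\lesssim\gamma(N)$. Here we use \eqref{eq_Bsmooth} and the following fact, which holds because $y$ is a bi-Lipschitz function of $x$ and $\partial e^{\pm(\Theta+\sigma)}=\cP_1$:
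\begin{equation}\label{eq_iso}
\parbox{0.85\textwidth}{At each time, $q$ is the image of $\partial_xu$ under a linear map which is bounded on $L^2$ and on $H^1$, and so is its inverse.}
\end{equation}
Proposition \ref{pro_str} now yields $\rho(N)\lesssim\gamma(N)+\delta\varsigma(N)$. Multiply by $N^{1/4}$, take the maximum over $N\leq N_0$, and absorb the last term. As $N_0$ is arbitrary, we obtain $\rho(N)\lesssim\gamma(N)$, which gives the first claim.

By \eqref{eq_nu} and \eqref{eq_sumbr}, applied to $P_{>N}r$, we get $\sum_{M\geq4N}\nu_M^2\lesssim\eps^{-2}\gamma(N)^2$. Summation over $N$ gives the second claim.

\subsection{Proof of the third energy estimate}
On a subinterval $J$ define
\[
\mu_M^2=M\sum_Y\norm{A_Mu\cdot A_M\tilde P_MY}{L^2(J\times\R)}^2,\qquad\eta(J)^2=\sum_M\log(2M)\,\mu_M^2.
\]
The quantity $\eta(J)^2$ is the integral over $J$ of a fixed nonnegative function, and $\eta(I)^2\lesssim\Sigma$ by part (2). Hence $[t_0,t_1]$ splits into $O(\Sigma)$ intervals on which $\eta$ is below any prescribed constant. It suffices to prove
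\begin{equation}\label{eq_goal}
\norm{v}{X}\lesssim\norm{v(t_0)}{L^2}+\norm{G}{X'}
\end{equation}
when $\eta=\eta([t_0,t_1])$ is small.

\medskip
\textbf{Gauge transform and normal form.}
By \eqref{eq_oper}, in the variables $(t,y)$ equation \eqref{eq_lin} keeps its form, with $\cL v$ on the left-hand side. Let $\Theta'$ be the phase with $2i\Theta'_y=\ell_1(u)[Z]$, and put $w=e^{\Theta'}v$. This removes the term containing $v_y$. By \eqref{eq_phase}, $\cL w$ is a finite sum of terms
\[
a\,Y^{\iota_1}\partial\bar w\qquad\text{and}\qquad a\,(\partial q^{\iota_1})w^{\iota_2}
\]
with decaying coefficients $a$, plus an \emph{admissible error}. By this we mean a function which is $O(\norm{G}{X'}+\delta\norm{w}{X})$ in $X'$.

By \eqref{eq_para}, we may replace each term by some $T^mw$, where $m$ is divisible by $\xi_1$ if $\iota_2=+$. Using a smooth partition of unity, we split $m=m_0+m_1+m_2$. The three pieces are supported in
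\[
\{|\xi_2|,|\xi_1+\xi_2|\geq2^{-10}\},\qquad\{|\xi_2|\leq2^{-9}\},\qquad\{|\xi_1+\xi_2|\leq2^{-9}\},
\]
respectively. By \eqref{eq_res}, $m_0/\Omega$ is a symbol.

For the rest of this section, $\bB=\sum\bB_M$ is the sum of the operators which Lemma \ref{lem_nf} associates with the pieces $m_0$. The input and output frequencies of $\bB_M$ are now both comparable to $M$. Let $\cV=\sum_M(\cV_M^1+\cV_M^2)$ be the sum of the operators $T^{m_1}+T^{m_2}$.

By Proposition \ref{pro_basic}(2), $T^{m_0}w=\partial F$ with $\norm{F}{L^2}\lesssim\delta\norm{w}{X}$. Also $bw_y=\partial(bw)-b_yw$. So \eqref{eq_nf2} shows that $\bB(Sw-\cV w)$ is an admissible error. By \eqref{eq_nf3}, the function $\tilde w=w-\bB w$ solves
\begin{equation}\label{eq_wt}
\cL\tilde w=H+\tilde G,\qquad H=\cV w-\bB\cV w,
\end{equation}
with an admissible error $\tilde G$.

Let $D^2=\sum_N[\tilde w]_N^2$, which is finite by \eqref{eq_sumbr}. By \eqref{eq_Bsmooth}, $\norm{w}{\fX}\lesssim D$. Hence the sequence
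\[
d_K=[\tilde w]_K+\sum_{K'\sim K}\norm{P_{K'}w}{X}
\]
has $\ell^2$-norm $O(D)$. Here and below, $\sim$ means comparability up to a large fixed constant.

\medskip
\textbf{Estimating $H$.}
Let $e=P_N^\pm e'$ for a regular function $e'$ with $[e']_N\leq1$. Define the translation invariant seminorm $\norm{f}{e}=\sup_h\norm{e\,\tau_hf}{L^1}$. We claim that
\begin{equation}\label{eq_H}
\norm{\tilde P_NH}{e}\lesssim\zeta_N:=D\sqrt{\log(2N)}\sum_{M\sim N}\mu_M+\sum_{M\gtrsim N}\mu_M\sum_{K\sim M}d_K.
\end{equation}

Put $\pi_K=\sup_h\norm{e\,\tau_hP_Kw}{L^2}$. We first show that
\begin{equation}\label{eq_pi}
\pi_K\lesssim d_K,\qquad\pi_K\lesssim K^{-1/2}d_K\ \ (K\geq8N),\qquad\sum_{K\leq N/8}\pi_K\lesssim N^{-1/2}\sqrt{\log(2N)}\,D.
\end{equation}
The first bound holds because $\pi_K\leq\norm{P_Kw}{L^4}$. For $K\geq8N$ or $K\leq N/8$, write $w=\tilde w+\bB w$. Lemma \ref{lem_bil} and \eqref{eq_nf1} give
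\[
\pi_K\lesssim\max(K,N)^{-1/2}d_K+\delta K^{-1/2}\sum_{K'\sim K}\pi_{K'}.
\]
This implies the second bound. For the third, sum over $K\leq N/8$. The terms with $K'\leq N/8$ are absorbed. The others have $K\sim K'\sim N$ and contribute $O(N^{-1/2}D)$.

On the supports of $m_1$ and $m_2$ we have $|\xi_1|\geq1/2$. Since $|a_{\ll M}|\lesssim A_Mu$, estimate \eqref{eq_ptw} and the Cauchy-Schwarz inequality give
\[
\norm{\cV^1_Mw}{e}\lesssim\mu_MM^{1/2}\sum_{K\leq\max(1,2^{-9}M)}\pi_K,\qquad\norm{\cV_M^2w}{e}\lesssim\mu_MM^{1/2}\sum_{M/4\leq K\leq4M}\pi_K.
\]
The spectra of $\cV_M^1w$ and $\cV^2_Mw$ lie in $\{M/2\leq|\xi|\leq5M\}$ and $\{|\xi|\leq2^{-8}M\}$, respectively.

Suppose that $N\geq8$. In $\tilde P_N\cV w$, the terms $\cV^1_M$ then occur only with $M\sim N$ and $K\leq N/8$, and the terms $\cV^2_M$ only with $K\geq8N$. Thus \eqref{eq_pi} gives $\norm{\tilde P_N\cV w}{e}\lesssim\zeta_N$. If $N<8$, there are additional terms with $M\lesssim1$, which are covered by the first bound in \eqref{eq_pi}.

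Finally, by \eqref{eq_nf1},
\[
\norm{\tilde P_N\bB\cV w}{e}\lesssim\delta N^{-1/2}\sum_{N'\sim N}\norm{P_{N'}\cV w}{e}.
\]
The only new terms here have $K\sim M\sim N$. We use the first bound in \eqref{eq_pi} for them, and the factor $N^{-1/2}$ compensates for $M^{1/2}$. This proves \eqref{eq_H}.

For fixed $M$ there are $O(\log(2M))$ dyadic numbers $N\lesssim M$. By the inequalities of Minkowski and Cauchy-Schwarz,
\begin{equation}\label{eq_zeta}
\norm{\zeta}{\ell^2}\lesssim\eta D.
\end{equation}

\medskip
\textbf{Conclusion.}
Take $e'$ to be a multiple of $\tilde w$ in \eqref{eq_H}. With \eqref{eq_wt} we obtain
\[
[\tilde w]_N\lesssim\norm{P_N\tilde w}{X}+\zeta_N+\norm{P_N\tilde G}{X'}+\sum_\pm\norm{[P_N^\pm,\cL]\tilde w}{X'}.
\]
By \eqref{eq_zeta} and Lemma \ref{lem_com}, it follows that
\begin{equation}\label{eq_D}
D\lesssim\norm{\tilde w}{\fX}+\norm{G}{X'}+(\eta+\delta)D.
\end{equation}

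We estimate $\norm{\tilde w}{\fX}$ by duality. Let $\Psi$ be regular with $\norm{\Psi}{\fN}\leq1$, and solve $\cL e'=\Psi$ with $e'(t_1)=0$. Since $b$ is real, and bounded together with its spatial derivatives, the energy method provides a regular solution. By Proposition \ref{pro_str} and \eqref{eq_sumbr}, $\sum_N[e']_N^2\lesssim1$. As $\cL$ is skew-adjoint,
\begin{align*}
|\langle\tilde w,\Psi\rangle|&\lesssim\norm{\tilde w(t_0)}{L^2}+|\langle\tilde G,e'\rangle|+\sum_{N,\pm}|\langle\tilde P_NH,P_N^\pm e'\rangle|\\
&\lesssim\norm{v(t_0)}{L^2}+\norm{G}{X'}+(\eta+\delta)D.
\end{align*}
By Proposition \ref{pro_basic}(1), $\norm{\tilde w}{\fX}$ obeys the same bound. Inserting it in \eqref{eq_D}, we obtain \eqref{eq_goal} for small $\eta$ and $\delta$. This completes the proof of Lemma \ref{lem_energy}.

\section{Proof of the main theorem}\label{s_proof}

The function $\bar u(-t)$ solves an equation of the same type as \eqref{eq_PDE}, so we consider only positive times. We fix $\eps=\eps(R)$ so small that Lemma \ref{lem_energy} applies to the linearization of \eqref{eq_scaled} and to the equation for $\partial_x^2u$. We solve the rescaled equation on $[0,1]$, which gives $T=\lambda^2$. By \emph{data} we mean rescaled elements of $B_R$. Constants may now depend on $\eps$, and Fourier multipliers act in $x$.

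\medskip
\textbf{Step 1: Smooth solutions.}
We use the following result of Marzuola, Metcalfe and Tataru \cite{MMT2,MMT3}; see also \cite[Theorem 1]{IT}.

\begin{pro}\label{pro_MMT}
Under \eqref{eq_cubic}, equation \eqref{eq_PDE} is locally well-posed in $H^s(\R)$ for $s>2$ and data of any size, with persistence of higher regularity. In particular, for each $u_0\in H^\infty$ there is a unique solution in $C([0,T_0];H^\infty)$ for some $T_0>0$.
\end{pro}

Let $u$ be a regular solution on $[0,T']$, $T'\leq1$. We claim that for all integers $k\geq2$,
\begin{equation}\label{eq_tame}
\norm{u}{L^\infty H^k}\leq C\big(k,\Sigma,\norm{u(0)}{H^{k-1}}\big)\big(1+\norm{u(0)}{H^k}\big).
\end{equation}
The function $v=\partial_x^ku$ solves \eqref{eq_lin}, where $G$ is a sum of monomials $c(u)\prod_i\partial_x^{j_i}u^\pm$ with $1\leq j_i\leq k$ and $1\leq\sum j_i\leq k+2$. The products of one factor of order $2$ and one of order $k$ do not occur in $G$, because they form $\ell_3$.

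For $k=2$ we have $|G|\lesssim(1+|u_x|^2)|v|+|u_x|+|u_x|^4$. Since $\norm{u_x}{L^\infty}\lesssim1+\norm{v}{X}$, on a subinterval $J$ we get
\[
\norm{G}{X'}\lesssim\big(|J|+\norm{u_x}{L^4(J\times\R)}^2\big)\big(1+\norm{v}{X}\big).
\]
Divide $[0,T']$ into $C(\Sigma)$ intervals on which the first factor is sufficiently small. Lemma \ref{lem_energy}(3) then gives \eqref{eq_tame}.

For $k\geq3$ we argue by induction. We have $\norm{G(t)}{L^2}\leq C(\norm{u(t)}{H^{k-1}})\norm{u(t)}{H^k}$. To see this, put a factor of highest order in $L^2$ and the others in $L^\infty$; at most one factor then requires the $H^k$-norm. The forms $\ell_j$ depend on $k$, so Lemma \ref{lem_energy}(3) may require a smaller value of $\eps$. This causes no difficulty, because the $H^1$- and $H^2$-norms are already bounded on $[0,T']$. We rescale once more and apply the lemma on boundedly many short intervals, on which the contribution of $G$ is absorbed. This proves \eqref{eq_tame}.

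If the maximal solution ceased to exist at a time $T^*\leq1$, then $u(t)$ would converge in $H^\infty$ as $t\to T^*$, by \eqref{eq_tame} and the equation. Proposition \ref{pro_MMT} would then extend it. Part (1) of the theorem follows.

\medskip
\textbf{Step 2: Differences.}
Let $u^\theta$, $0\leq\theta\leq1$, be the solutions whose data form the segment between two data in $H^\infty$. Let $\Sigma_*$ be the supremum of $\Sigma$ over this segment. We claim that
\begin{equation}\label{eq_diff}
\norm{u^1-u^0}{L^\infty L^2}\leq2e^{C\Sigma_*}\norm{u^1(0)-u^0(0)}{L^2}.
\end{equation}
By \eqref{eq_tame}, the family $u^\theta$ is bounded in every $H^k$. The difference $v=u^{\theta'}-u^\theta$ solves the linearization of \eqref{eq_scaled} at $u^\theta$, up to a quadratic error $G$. This equation has the form \eqref{eq_lin}, and
\[
\norm{G(t)}{L^2}\leq C'\norm{v(t)}{H^2}^2\leq C''\norm{v(t)}{L^2}^{3/2},
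\]
with constants depending on the segment. If $|\theta'-\theta|$ is small, Lemma \ref{lem_energy}(3) and a continuity argument give $\norm{v}{L^\infty L^2}\leq2e^{C\Sigma_*}\norm{v(0)}{L^2}$. Summing over a fine partition of $[0,1]$, we obtain \eqref{eq_diff}.

\medskip
\textbf{Step 3: Data in $H^1$.}
Let $\mathcal C$ be a set of data which is compact in $H^1$. For $u_0\in\mathcal C$, let $u^n$ be the solution with datum $P_{\leq2^n}u_0$. The supremum $\gamma_*(N)$ of $\gamma(N)$ over $\mathcal C$ tends to zero as $N\to\infty$. Fourier multipliers bounded by one do not increase $\gamma$. Hence, on the segment between $u^n(0)$ and $u^{n+1}(0)$,
\[
\gamma(N)\leq\min\big(\gamma_*(N),\,C2^nN^{-1/4}\big).
\]
Therefore $\Sigma_*\lesssim1+\sum_{N\leq2^{8n}}\gamma_*(N)^2=o(n)$. By \eqref{eq_diff},
\[
\norm{u^{n+1}-u^n}{L^\infty L^2}\lesssim e^{o(n)}2^{-n}.
\]
Thus $u^n$ converges in $C([0,1];L^2)$, uniformly on $\mathcal C$.

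By Lemma \ref{lem_energy}(2) and \eqref{eq_iso}, we have for all $M$, $N$ and $n$
\[
\norm{P_{>M}\partial_xu^n}{L^\infty L^2}\lesssim\gamma_*(N)+N/M.
\]
So the convergence takes place in $C([0,1];H^1)$, again uniformly on $\mathcal C$. Denote the limit by $\Phi(u_0)$.

For fixed $n$, the map $u_0\mapsto u^n$ is continuous into $C([0,1];H^1)$ by \eqref{eq_diff} and \eqref{eq_tame}. Hence $\Phi$ is continuous on compact sets, and therefore continuous. For $u_0\in H^\infty$, \eqref{eq_diff} shows that $\Phi(u_0)$ is the smooth solution. The extension is unique by density.

The bounds in part (2) follow from Lemma \ref{lem_energy}(1). We may pass to the limit in the equation after writing $g(u)u_{xx}=\partial_x(g(u)u_x)-dg(u)[u_x]u_x$. This proves part (2).

\medskip
\textbf{Step 4: Data in $H^s$.}
Let $s>1$, $k=\lfloor s\rfloor+1$ and $\vartheta=k-s$. On bounded subsets of $H^s$, $\gamma(N)$ decays like a negative power of $N$, so $\Sigma$ is bounded. Following the frequency envelope method \cite{Tao}, put
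\[
c_n^2=2^{-2\vartheta n}+\int\min\Big(\frac{\langle\xi\rangle}{2^n},\frac{2^n}{\langle\xi\rangle}\Big)^{2\vartheta}\langle\xi\rangle^{2s}|\hat u_0(\xi)|^2d\xi.
\]
This sequence is square summable, uniformly on compact subsets of $H^s$. By \eqref{eq_diff} and \eqref{eq_tame},
\[
\norm{u^{n+1}-u^n}{L^\infty L^2}\lesssim2^{-sn}c_n,\qquad\norm{u^n}{L^\infty H^k}\lesssim2^{\vartheta n}c_n.
\]
Hence $\norm{P_{2^j}(u^{n+1}-u^n)}{L^\infty H^s}\lesssim2^{-\vartheta|j-n|}c_n$. By Young's inequality, $u^n$ converges in $C([0,1];H^s)$, uniformly on compact subsets of $H^s$. Continuity follows as in Step 3. The proof of Theorem \ref{thm_main} is complete.

\subsection{Global well-posedness}
We finally prove Corollary \ref{cor_global}. Put $\Gamma(\varrho)=(1+2\varrho\Lambda'(\varrho)^2)^{1/2}$ and
\[
u=\psi\,\exp\Big(\int_0^{|\psi|^2}\frac{\Gamma(\varrho)-1}{2\varrho}\,d\varrho\Big).
\]
Since $\Gamma\geq1$ and $\Gamma(0)=1$, this defines a smooth odd diffeomorphism of $\C$. It induces a homeomorphism of $H^s(\R)$, $s\geq1$, which preserves bounded sets, as does its inverse.

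Where $\psi\neq0$, write $\psi=e^{\phi+i\theta}$. Modulo terms without second derivatives, \eqref{eq_film} reads
\[
\phi_t=-\theta_{xx},\qquad\theta_t=\Gamma^2\phi_{xx}.
\]
As $d\log|u|=\Gamma\,d\phi$, this becomes $u_t=i\Gamma u_{xx}$, and by continuity the principal part is the same at $\psi=0$. Hence
\[
u_t=i\Gamma u_{xx}+Q(u)[u_x]+iV'u,
\]
where $\Gamma$ and $V'$ are smooth even functions of $u$, and $Q(u)$ is a quadratic form which is smooth and odd in $u$. This equation satisfies \eqref{eq_cubic}. So Theorem \ref{thm_main} holds for \eqref{eq_film}. The quantities \eqref{eq_cons} are continuous on $H^1$ and are therefore conserved by the extended flow.

For fixed mass, the Gagliardo-Nirenberg inequality gives
\[
\int|\psi|^{2\nu}dx\lesssim\norm{\partial_x\psi}{L^2}^{\nu-1}\qquad\text{and}\qquad\int|\psi|^{2\nu}dx\lesssim\big\lVert\partial_x|\psi|^2\big\rVert_{L^2}^{2(\nu-1)/3}.
\]
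Under either assumption on $V$, the mass and the energy thus bound the $H^1$-norm. The lifespan in Theorem \ref{thm_main} depends only on this norm, so the theorem can be iterated indefinitely. This proves Corollary \ref{cor_global}.

\end{document}
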